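\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\wt}{\widetilde}
\newcommand{\mc}{\mathcal}
\newcommand{\Hb}{\overline{H}{}^1}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title{Topological concordance of fibered knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that topologically concordant tight fibered knots are isotopic, as conjectured by Baker. In particular $L$-space knots are linearly independent in the concordance group. We also show that every topologically slice fibered knot is smoothly slice in a rational homology ball, and that it is homotopy ribbon if $\Delta(t)$ and $\Delta(-t)$ are coprime. Thus the upsilon type invariants of a fibered knot depend only on its topological concordance class. The main tool is a Kleinian group associated to a slice disk.
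\end{abstract}
\maketitle

\section{Introduction}
In \cite{CG} Casson and Gordon proved that a fibered knot is homotopy ribbon in a homotopy four-ball exactly when its closed monodromy extends over a handlebody. Miyazaki \cite{Miy}, and recently Agol and Ren \cite{AR}, developed this into a structure theory for ribbon concordances of fibered knots. The consequences of that theory for concordance are conditional on the slice-ribbon conjecture.

In this paper we obtain an extension of the monodromy from an arbitrary locally flat slice disk. We give three applications.

\subsection{}
A fibered knot $K\subset S^3$ is \textbf{tight} if it supports the tight contact structure. Equivalently it is strongly quasipositive, or $\tau(K)=g(K)$ \cite{Hed}. Generalizing a question of Rudolph, Baker \cite[Conjecture 1]{Bak} conjectured that concordant tight fibered knots are equal, and showed that this would follow from the slice-ribbon conjecture. We prove it in the topological, hence also in the smooth, category.

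\begin{thm}\label{baker}
Topologically concordant tight fibered knots are isotopic.
\end{thm}

The second part of the next statement was conjectured by Abe and Tagami \cite[Conjecture 3.4]{AT}.

\begin{cor}\label{lspace}
Prime tight fibered knots are linearly independent in the topological concordance group. In particular, so are the non-trivial $L$-space knots.
\end{cor}

Independence has been established for torus knots \cite{Lit} and for certain families of iterated torus knots \cite{HKL,CKP}. As for hyperbolic knots, Alfieri \cite{Alf} used upsilon type invariants to show that the $L$-space pretzel knots $P(-2,3,q)$, $q\geq 7$, are not smoothly concordant to sums of algebraic knots. Borodzik and Teragaito \cite{BT} found infinitely many hyperbolic $L$-space knots outside the subgroup generated by algebraic knots. By Corollary \ref{lspace}, all hyperbolic $L$-space knots are linearly independent modulo that subgroup.

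\subsection{}
Knot Floer homology detects many topologically slice knots that are not smoothly slice. None of them can be fibered.

\begin{thm}\label{rational}
The closed monodromy of a topologically slice fibered knot extends over a compact three-manifold whose mapping torus is a rational homology circle. The knot is therefore smoothly slice in a rational homology ball.

Consequently, topologically concordant fibered knots have stably equivalent complexes $CFK^\infty$. They have the same $\tau$, the same $\Upsilon$, and the same invariants $\Upsilon^C$ and $\Upsilon_{C^\pm,C}$ of \cite{Alf}.
\end{thm}

\subsection{}
The topological form of the slice-ribbon conjecture predicts that slice knots are homotopy ribbon. We prove this for fibered knots under a condition on the Alexander polynomial.

\begin{thm}\label{ribbon}
Let $K$ be a fibered knot such that $\Delta_K(t)$ and $\Delta_K(-t)$ are coprime in $\Q[t^{\pm1}]$. Then $K$ is topologically slice if and only if its closed monodromy extends over a handlebody, that is, if and only if $K$ is homotopy ribbon in a smooth homotopy four-ball.
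\end{thm}

We do not know whether the condition can be removed. Its only role is to prevent a power of the monodromy from carrying a pseudo-Anosov piece to its own mirror image.

\subsection{}
In Section \ref{unif} we turn duality in the covers of the disk exterior into a Kleinian group normalized by the monodromy. In Section \ref{pA} we use this group to show that, after a compression, the pseudo-Anosov pieces come in mirror pairs. Section \ref{twists} shows that the twists between the pieces cancel, and Section \ref{moves} builds the three-manifold.

Several ideas are borrowed. Duality in towers of double covers comes from \cite{CG}, and $L^2$ methods entered concordance with \cite{COT}. Theorem \ref{klein} adapts the dipole method of Hilbert and Koebe. Proposition \ref{partner} is related to McMullen's work on the skinning map \cite{McM} and to Schramm's transboundary extremal length \cite{Sch}. Signature defects of $p$-covers and of mapping tori were studied in \cite{Cha,CHH}. Section \ref{moves} is in the spirit of Bonahon \cite{Bon}.

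\section{A quick review of duality in towers}\label{towers}
Let $K$ be a non-trivial, topologically slice fibered knot, with closed monodromy $\phi\colon F\to F$. By the Fox--Milnor condition $F$ has genus $g\geq2$. Let $W$ be the exterior of a slice disk, $V$ its infinite cyclic cover, and $t$ the deck transformation, so that $\partial V=F\times\R$.

Denote by $\Pi$ the pro-$2$ completion of $\pi_1V$. Its cohomology is always continuous cohomology. Let $\Pi=\Pi_0\supset\Pi_1\supset\cdots$ be its Frattini series, and set $n_i=[\Pi:\Pi_i]$. Let $N\subset\Pi$ be the image of $\pi_1V$, let $H_0\subset N$ be the image of $\pi_1F$, and let $\Gamma=N\rtimes\langle t\rangle$ be the corresponding quotient of $\pi_1W$. A space $Y$ with a homomorphism $\pi_1Y\to N$ has an $N$-cover $\wt Y$ and a $\Pi/\Pi_i$-cover $Y_i$. These may be disconnected.

Milnor's theorem \cite{Mil} says that an infinite cyclic cover of a compact oriented four-manifold satisfies three-dimensional Poincar\'e--Lefschetz duality over any field in which its homology is finite dimensional. The fundamental class is the integral class dual to the covering. This is a formal consequence of Poincar\'e duality, and holds for topological manifolds.

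\begin{lem}\label{dual}
The indices $n_i$ are finite, and the following hold.
\begin{enumerate}
\item The cover $(V',F')$ of $(V,F)$ given by an open subgroup of $\Pi$ satisfies three-dimensional duality over $\F$ and $\Q$.
\item For $k=\F$ or $\Q_2$, the image of $H^1(\Pi_i;k)\to H^1(F_i;k)$ is a Lagrangian. For $k=\Q_2$ it is defined over $\Q$.
\item For $k=\F$ or $\Q_2$ and $a\geq0$, the map $t^{2^a}-1$ is invertible on $H^2(\Pi;k)$.
\end{enumerate}
\end{lem}
\begin{proof}
Since $W$ is a homology circle, $t-1$ is bijective on the finitely generated $\F[t^{\pm1}]$-module $\wt H_*(V;\F)$, which is therefore finite. By the Gysin sequence finiteness passes to double covers, hence to $V'$. In particular $n_i<\infty$. A power of $t$ lifts to $V'$ with compact quotient. The chain complex of $V'$ is acyclic over the field of rational functions with $\F$ coefficients, hence also with $\Q$ coefficients. Milnor's theorem now gives (1).

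By (1) the image of $H^1(V_i)$ in $H^1(F_i)$ is a Lagrangian over $\F$ and over $\Q$. We have $H^1(V_i;\F)=H^1(\Pi_i;\F)$. The abelianization of $\Pi_i$ is the $2$-adic completion of $H_1(V_i;\Z)$, and this completion is exact on finitely generated $\Z[t^{\pm1}]$-modules. This gives (2).

For any group, $H^2$ of the pro-$2$ completion injects in $H^2$ of the group with $\F$ coefficients. So $H^2(\Pi;\F)\subset H^2(V;\F)$, which proves (3) over $\F$. Nakayama's lemma, applied to $H^2(\Pi;\Z_2)$, proves it over $\Q_2$.
\end{proof}

The next lemma plays the role of the loop theorem of \cite{CG}.

\begin{lem}\label{tf}
The group $H_0$ is infinite and torsion-free.
\end{lem}
\begin{proof}
It is infinite by Lemma \ref{dual}(2). If it has torsion then it contains an element $\gamma$ of order two. Choose $i$ with $\gamma\notin\Pi_i$, and set $\Pi'=\Pi_i\langle\gamma\rangle$. We use $\F$ coefficients. Let $x\in H^1(\Pi')$ have kernel $\Pi_i$. Restriction to $\langle\gamma\rangle$ is a linear form on $H^2(\Pi')\subset H^2(V')$. By duality it is given by cup product with some $y\in H^1(V',F')$, and in particular $yx^2[V']=1$.

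Since $[V']$ is integral, $Sq^1(yx)=y^2x+yx^2$ vanishes on it, so $y^2x[V']=1$. This says that $yx$, viewed in $H^2(\Pi')$, is non-zero on $\langle\gamma\rangle$. Hence $y(\gamma)=1$. But $\gamma$ is represented by a loop in $F'$, where $y$ vanishes.
\end{proof}

We refer to \cite{Luck} for von Neumann dimension and Fuglede--Kadison determinants, and write $\Hb$ for reduced $L^2$-cohomology. L\"uck's approximation theorem says that the von Neumann rank of a matrix over $\Z N$ is the limit of the ranks of its reductions to $\Q[\Pi/\Pi_i]$, divided by $n_i$.

\section{The Kleinian group of a slice disk}\label{unif}
Fix a Riemannian metric and a smooth triangulation on $F$, and take $\phi$ piecewise linear. Set $\Omega=\wt F$, and let $\Omega_0$ be the base component, whose stabilizer in $N$ is $H_0$. The group $N$ acts conformally on $\Omega$, and $\Gamma$ acts by bi-Lipschitz maps.

\subsection{A Lagrangian of exact forms}
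A \textbf{filling} is a finite connected complex $Z\supset F$ such that $[F]=0$ in $H_2(Z;\Q)$, together with an extension of $\pi_1F\to N$ to $\pi_1Z$. Fillings exist because $[F]=0$ in $H_2(V)$. The image of $H^1(Z_i;\Q_2)$ in $H^1(F_i;\Q_2)$ is isotropic and contains the image of $H^1(\Pi_i;\Q_2)$. Hence
\begin{equation}\label{same}
\text{the image of $H^1(Z_i;\Q)$ in $H^1(F_i;\Q)$ is the Lagrangian of Lemma \ref{dual}(2).}
\end{equation}
In particular it is $t$-invariant.

Let $\mc A_Z$ be the space of continuous functions $f\colon\wt Z\to\C$ with $\sum_\sigma \mathrm{Lip}(f|_\sigma)^2<\infty$, where $\sigma$ runs over the simplices. It is closed under composition with Lipschitz maps $\C\to\C$. Let $L$ be the closure of $\{df|_\Omega : f\in\mc A_Z\}$ in the space $L^2(\Omega)$ of square integrable one-forms.

\begin{prop}\label{lag}
There is an orthogonal splitting $L^2(\Omega)=L\oplus *L$. The space $L$ is independent of $Z$ and is $\Gamma$-invariant. Its image in $\Hb(\wt F)$ is the closure of the image of $\Hb(\wt Z)$.
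\end{prop}
\begin{proof}
Let $f,f'\in\mc A_Z$. Integrating $df\wedge df'$ over all the lifts of each two-simplex defines, by Stokes' theorem, a cocycle on $Z$. Its value on $[F]=0$ is $\int_\Omega df\wedge df'$. Thus $L$ is isotropic, that is, $L\perp *L$. The same computation with cup products shows that the image of $\Hb(\wt Z)$ is isotropic.

Enumerate the kernel of $\pi_1Z\to N$, and let $Z^m$ be the filling obtained by attaching disks along its first $m$ elements. By \eqref{same} and approximation, the $\ell^2$-cocycles of $\wt Z^m$ have image of dimension $g-1$ in $\Hb(\wt F)$, which has dimension $2g-2$. These spaces of cocycles form a decreasing sequence of closed subspaces of the cochains of $\wt Z$. Apply continuity of dimension to them and to the kernels of their maps to $\Hb(\wt F)$. It follows that their intersection also has image of dimension $g-1$.

A cocycle in the intersection has no periods on $\wt Z$. So it is the coboundary of a function on the vertices, whose affine extension lies in $\mc A_Z$. Since $L$ contains $dC_c^\infty(\Omega)$, the harmonic forms in $L$ have dimension at least $g-1$. The Hodge decomposition now gives the splitting and the last assertion.

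If $Z$ and $Z'$ are fillings, so is $Z\cup_FZ'$. Its space $L$ is maximal isotropic and is contained in those of $Z$ and $Z'$, so the three agree. Since $t$ carries fillings to fillings, it preserves $L$.
\end{proof}

\subsection{Uniformization}
Let $E\subset L^2(S^2)$ be the closure of the smooth exact one-forms on the Riemann sphere. Then $L^2(S^2)=E\oplus *E$.

\begin{thm}\label{klein}
There is a union $\Omega'\supset\Omega_0$ of components of $\Omega$, with stabilizer $H\subset N$, and a conformal embedding $\Omega'\subset S^2$ of full measure, such that:
\begin{enumerate}
\item the $N$-translates of $\Omega'$ partition $\Omega$, and $L=\bigoplus_{n\in N/H}nE$;
\item $H$ is a Kleinian group with domain of discontinuity $\Omega'$;
\item each element of $\Gamma$ preserving $\Omega_0$ preserves $\Omega'$, and extends to a quasiconformal homeomorphism of $S^2$.
\end{enumerate}
\end{thm}
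\begin{proof}
Let $\zeta$ be a local coordinate on $\Omega_0$ and $\eta$ a cut-off function equal to $1$ near $\zeta=0$. By Proposition \ref{lag} every square integrable $(0,1)$-form is the $(0,1)$-part of an element of $L$. Pick $\alpha\in L$ with $\alpha^{0,1}=-\bar\partial\eta/\zeta$, and $u_k\in\mc A_Z$ with $du_k\to\alpha$.

Subtract constants so that $u_k$ converges in $W^{1,2}_{loc}(\Omega_0)$. Pass to a subsequence such that on each other component $u_k$ either converges in $W^{1,2}_{loc}$ or tends to $\infty$ almost everywhere. Call the limit $u$. Then $z=u+\eta/\zeta$ is a holomorphic map $\Omega\to S^2$, with a simple pole at $\zeta=0$.

For $f\in C^\infty(S^2)$ the forms $d(f\circ u_k)\in L$ are bounded, and converge weakly to $d(f\circ u)$. The difference $f\circ z-f\circ u$ is smooth with compact support. Thus
\begin{equation}\label{comp}
d(f\circ z)\in L\qquad\text{for all } f\in C^\infty(S^2).
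\end{equation}

Let $\Omega'$ be the union of the components on which $z$ is not constant, and let $m(w)$ be the number of preimages of $w$ in $\Omega'$. Let $m'(w)$ count those outside a small disk about the pole, on which $z$ is injective. Then $m'$ is integrable on $\C$, because $\alpha$ is square integrable. As $L$ is isotropic, \eqref{comp} gives $\int_{S^2}m\,df\wedge df'=0$ for all smooth $f,f'$. So $m$ is almost everywhere constant. Near $\infty$ we have $m=1+m'$, so the constant is $1$. Since $z|_{\Omega'}$ is open, it is an embedding with image of full measure.

Identify $L^2(\Omega')$ with $L^2(S^2)$. By \eqref{comp} we have $E\subset L$, hence $L\perp *E$. So the projection of $L$ to $L^2(\Omega')$ is $E$. Say that a union of components \emph{splits} if its characteristic function $\chi$ satisfies $\chi L\subset L$. We have shown that $\Omega'$ splits. It is minimal among non-empty sets that split, because $\chi E\subset E$ forces $d\chi=0$ on $S^2$ in the sense of distributions. The sets that split are closed under intersection and under $\Gamma$. So each translate of $\Omega'$ is equal to $\Omega'$ or disjoint from it. This proves (1).

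Suppose that $h\in\Gamma$ preserves $\Omega'$, so that $h^*E=E$. Let $q$ be a quasiconformal homeomorphism of $S^2$ with the same Beltrami coefficient as $h$. Then $h'=h\circ q^{-1}$ is conformal and injective on an open set of full measure, and $h'^*E\subset E$. Normalize by M\"obius maps so that $h'$ is defined at $\infty$ and fixes it. Then $h'$ is bounded on bounded sets. Hence the almost everywhere defined $(1,0)$-forms $dh'$ and $2h'dh'$ agree, locally on $\C$, with elements of $E$. By Weyl's lemma they are holomorphic on $\C$. So $h'$ extends meromorphically to $S^2$, and is M\"obius.

This proves (3), and shows that $H$ acts by M\"obius maps. It acts freely and properly on $\Omega'$ with quotient $F$. Since $F$ is compact and $\Omega'$ is dense, $\Omega'$ is the whole domain of discontinuity.
\end{proof}

We do not claim that $H$ is finitely generated or torsion-free.

\section{Pseudo-Anosov pieces}\label{pA}
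The subgroup $H_0\subset H$ is finitely generated and torsion-free, and $\Omega_0$ is an invariant component of its domain of discontinuity $\Omega(H_0)$. Let $C$ be a relative compact core of its Kleinian manifold. Since $\pi_1F\to\pi_1C$ is onto, $C$ is a compression body with outer boundary $F$. Its inner boundary $S$ is incompressible, and may be empty or disconnected. The map $\phi$ preserves the kernel of $\pi_1F\to\pi_1C$, so it extends over $C$. We write $\psi$ for the extension and for its restrictions.

\begin{lem}\label{tori}
The first return map of $\psi$ on a torus component of $S$ is isotopic to a periodic map.
\end{lem}
\begin{proof}
Since $\psi-1$ is invertible on $H_1(S;\Z)$, the trace is $1$ or $3$. Suppose it is $3$, and that the orbit has length $2^am$ with $m$ odd. Let $S'$ be the orbit of the torus under $\psi^{2^a}$. The image of $H^1(\Pi;\Q_2)$ in $H^1(S;\Q_2)$ is the symplectic reduction of a Lagrangian, so it is a Lagrangian. Its projection to $H^1(S';\Q_2)$ is therefore coisotropic. It is also isotropic, because $[S']$ pairs trivially with $H^2(\Pi;\Q_2)$ by Lemma \ref{dual}(3). Hence $t^{2m}-3t^m+1$ has the form $\pm t^mf(t)f(t^{-1})$ with $f\in\Z[t]$. But its value at $-1$ is $5$.
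\end{proof}

We recall the theorems of Ahlfors and Bonahon in this setting \cite{Mar,Bon2}. The surface $\Omega(H_0)/H_0$ has finite hyperbolic area, and the components of $\Omega(H_0)$ other than $\Omega_0$ are disks. Remove from $S$ the tori and the parabolic curves. Each remaining component $R$ faces an end that is either geometrically finite or simply degenerate. The lifts of the geometrically finite $R$ correspond to the disks just mentioned, with the same stabilizers. A degenerate $R$ is filled by its ending lamination.

By Theorem \ref{klein}(3), $\psi$ preserves the parabolic curves and the ending laminations. Let $P$ be a pseudo-Anosov piece in the Nielsen--Thurston decomposition of $\psi|_S$. It lies in one of the surfaces $R$. Set $B=\pi_1P\subset H_0$. Choose $s\in\Gamma\setminus N$ that preserves $\Omega_0$, normalizes $B$, and induces on it a pseudo-Anosov automorphism $\theta$.

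\subsection{Degenerate ends}

\begin{prop}\label{nodeg}
The surface $R$ containing $P$ is geometrically finite.
\end{prop}
\begin{proof}
Suppose not. Since $\theta$ preserves the ending lamination $\mu$, we have $R=P$, and $\mu$ is one of the two invariant laminations $\mu,\nu$ of $\theta$. Replacing $s$ by $s^{-1}$ if necessary, $\theta$ expands $\mu$ and contracts $\nu$. Consider the representations $b\mapsto\theta^k(b)$ of $B$, for $k\geq0$. In all of them $\mu$ has length zero and $\nu$ has bounded length. Thurston's double limit theorem \cite[Section 6]{Thu} says that discrete faithful representations, parabolic on the boundary, in which a binding pair of laminations has bounded length are precompact up to conjugacy. So if $b_1,\dots,b_r$ are standard generators of $B$, there are points $o_k\in\mathbb H^3$ with
\begin{equation}\label{ok}
\sup_{k\geq0,\;j}\ d\big(o_k,\theta^k(b_j)o_k\big)<\infty .
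\end{equation}
We show that this forces the mapping torus of $\theta$ to have zero volume.

\smallskip\noindent\emph{Step 1: a determinant.}
Let $\mc C=\ell^2(\Gamma)^r$ be the one-cochains, with coefficients in $\ell^2\Gamma$, of the standard presentation complex of $B$. Choose a filling $Z\supset C$, and consider
\[\mc B\subset\mc U\subset\mc Z\subset\mc C .\]
Here $\mc B$ is the closure of the coboundaries, $\mc U$ is the closure of the restrictions of cocycles of $Z$, and $\mc Z$ is the space of cocycles. All are induced from Hilbert $N$-modules.

Lift $\theta$ to an automorphism of the free group on the $b_j$, preserving the relator up to conjugacy if $P$ is closed. Then $s$ acts on $\mc C$ by an invertible $\Gamma$-linear operator $T$, the product of the Fox Jacobian $J$ of $\theta$ with a right translation. It preserves the filtration. For $\mc U$ this follows from Proposition \ref{lag}, since the cocycles of $H_0$ form a closed subspace of those of $\pi_1F$.

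For an invariant subquotient $X$ induced from $N$, set $e(T|X)=\log\det_\Gamma(1-T|X)$. This is additive along invariant filtrations. The number $-e(T|\mc C)$ is the $L^2$-torsion of the mapping torus of $\theta$, since the cells of dimension zero and two of $P$ contribute factors $\det(1-\gamma)=1$ with $\gamma\in\Gamma$ of infinite order. By L\"uck and Schick \cite{LS}, the $L^2$-torsion of a finite volume hyperbolic three-manifold is $-\mathrm{vol}/6\pi$. Hence
\begin{equation}\label{vol}
e(T|\mc C)>0 .
\end{equation}
We will prove that $e\leq0$ on each of the four quotients of the filtration.

\smallskip\noindent\emph{Step 2: tame modules.}
Call $X$ \emph{tame} if the operators $T^k|X$, $k\geq0$, are bounded in measure. That is, for each $\epsilon>0$ there is $c$ such that the spectral projection of $|T^k|$ for $(c,\infty)$ has trace less than $\epsilon$ for all $k$. We need three facts; see \cite{FK} for the measure topology.

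(i) \emph{If $X$ is tame then $e(T|X)\leq0$.} Multiplication by the characters of $\Gamma/N$ conjugates $T$ to $\omega T$ for any $|\omega|=1$, and preserves the trace. Factoring $1-T^k$ we get
\[k\,e(T|X)=\log\det(1-T^k)\leq\tfrac12\operatorname{tr}\log\big(2+2|T^k|^2\big)\leq c_\epsilon+\epsilon k\log(1+\|T\|).\]
Divide by $k$, let $k\to\infty$, and then let $\epsilon\to0$.

(ii) \emph{If the vectors with bounded forward orbit generate a dense submodule, then $X$ is tame.} Finitely many such vectors $\xi_j$ define an affiliated operator $\Xi\colon\ell^2(\Gamma)^m\to X$, with $\|T^k\Xi\|_2^2=\sum\|T^k\xi_j\|^2$ bounded. If $p$ is the spectral projection of $|\Xi^*|$ for $[\delta,\infty)$, then $\|T^kp\|_2\leq\delta^{-1}\|T^k\Xi\|_2$. We can make the trace of $1-p$ as small as we like.

(iii) \emph{If $X'$ has a bounded injective $\Gamma$-linear intertwiner into a tame module, then $X'$ is tame.} Indeed, the intertwiner has an affiliated left inverse, and multiplication by a fixed affiliated operator preserves boundedness in measure.

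\smallskip\noindent\emph{Step 3: three quotients are tame.}
The element $s$ acts unitarily on cochains of degree zero and two. So $\mc B$ is tame by (ii), and $\mc C/\mc Z$ is tame by (iii).

Use the ball model of $\mathbb H^3$. For $f$ smooth on the closed ball and $y\in\mathbb H^3\cup\Omega'$, define a cocycle of $B$ by
\[\xi_{f,y}(b)(x)=f(xby)-f(xy)\quad\text{for }x\in H,\]
and by zero for $x\in\Gamma\setminus H$. A small disk in $\Omega'$ has disjoint $H$-translates, and its visual measure from $y\in\mathbb H^3$ is at least a constant times $e^{-2d(0,y)}$. Therefore
\begin{equation}\label{poin}
\sup_{y\in\mathbb H^3}\ \sum_{x\in H}e^{-2d(0,xy)}<\infty .
\end{equation}
For $y,y'$ in a fixed compact subset of $\mathbb H^3\cup\Omega'$, the Euclidean distance from $xy$ to $xy'$ is $O(e^{-d(0,x0)})$. So $\xi_{f,y}$ is square summable, and its class modulo $\mc B$ does not depend on $y$. Taking $y\in\Omega_0$, Proposition \ref{lag} and Theorem \ref{klein}(1) show that these classes generate a dense submodule of $\mc U/\mc B$. Taking $y=o_k$, we see from \eqref{ok} and \eqref{poin} that
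\[\|T^k\xi_{f,o_k}\|^2=\sum_j\sum_{x\in H}\big|f(x\theta^k(b_j)o_k)-f(xo_k)\big|^2\]
is bounded. So $\mc U/\mc B$ is tame by (ii).

\smallskip\noindent\emph{Step 4: $\det(T|\mc Z/\mc U)=1$.}
Let $\mc U_i$ be the space of restrictions to $P_i$ of the cocycles of $Z_i$. It is rational, and $s$-invariant by \eqref{same}. So $s$ preserves a lattice in it and has determinant $\pm1$. If $p_i$ is the orthogonal projection on $\mc U_i$, this says that
\[\operatorname{tr}\log(p_iJ^*Jp_i+1-p_i)=0 .\]

Now $p_i$ is the support projection of $\rho q_i\rho^*$, where $q_i$ is the projection on the kernel of the coboundary of $Z_i$ and $\rho$ is the restriction map. By approximation, the normalized ranks of the coboundary and of $\rho q_i$ converge to their von Neumann counterparts. Hence first $q_i$, and then $p_i$, can be approximated in the normalized trace norm by polynomials in matrices over $\Z N$, uniformly for large $i$. So the joint moments of $p_i$, $J$ and $J^*$ converge to those of the projection on $\mc U$, $J$ and $J^*$.

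The operators under the logarithm have spectrum in a fixed compact subset of $(0,\infty)$. Passing to the limit gives $\det(T|\mc U)=1$. In the same way $\det(T|\mc Z)=1$.

\smallskip\noindent\emph{Step 5: the last quotient.}
All coefficients are in $\ell^2\Gamma$. Let $X\subset\Hb(P,\partial P)$ be the annihilator of $\mc U/\mc B\subset\Hb(P)$ under Poincar\'e duality. The closure of the image of $\Hb(Z)$ in $\Hb(S)$ is a Lagrangian: it is isotropic because $S$ is homologous to $F$, and it has half the dimension by \eqref{same} and approximation. An element of $X$, extended by zero to $S$, annihilates this Lagrangian and so belongs to it. Thus $\Hb(P,\partial P)\to\Hb(P)$ maps $X$ into $\mc U/\mc B$. This map is injective, since the boundary curves have infinite order. So $X$ is tame by (iii).

The action of $T$ on $\mc Z/\mc U$ is dual to that of $T^{-1}$ on $X$. By Step 4, $\det(T|X)=1$, and so
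\[e(T|\mc Z/\mc U)=e(T^{-1}|X)=e(T|X)-\log\det(T|X)\leq0 .\]
Together with Step 3, this contradicts \eqref{vol}.
\end{proof}

\subsection{Geometrically finite ends}
By Proposition \ref{nodeg}, $B$ and $s$ preserve a disk component $U\neq\Omega_0$ of $\Omega(H_0)$, with stabilizer $G=\pi_1R$. The components of $\Omega'$ contained in $U$ fill it up to measure zero.

\begin{lem}\label{diam}
Suppose $\infty\in\Omega_0$. Then $\sum(\diam D)^2<\infty$, where $D$ runs over the components of $\Omega'$ other than $\Omega_0$.
\end{lem}
\begin{proof}
Let $O\subset\Omega_0$ be a round disk about $\infty$ with disjoint $H$-translates. Write $D=h\Omega_0$ with $h\in H\setminus H_0$. Then $h^{-1}\Omega_0$ lies in a disk component $U_h$ of $\Omega(H_0)$. The domain $hU_h$ contains $O$ and misses $D$. By Koebe's theorem its hyperbolic density at $\infty$, in the coordinate $1/z$, is at least $\frac12\diam D$. The square of the density is subharmonic, so the hyperbolic area of $h^{-1}O$ in $U_h$ is at least a constant times $(\diam D)^2$. For distinct $D$ the disks $h^{-1}O$ embed disjointly in $\Omega(H_0)/H_0$, which has finite area.
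\end{proof}

\begin{prop}\label{partner}
The group $B$ preserves a component $D\subset U$ of $\Omega'$.
\end{prop}
\begin{proof}
The $G$-orbits of components $D\subset U$ project to disjoint open connected subsets of $U/G$, which are permuted by $s$. So the stabilizer $G_D$, if non-trivial, is the group of an essential subsurface of $R$. The boundaries of these subsurfaces are disjoint up to isotopy. They form finitely many isotopy classes, and so are periodic. Thus each subsurface either contains $P$ or can be isotoped off $P$. Suppose by contradiction that the second case always occurs.

Choose essential non-peripheral simple closed curves $\alpha,\beta$ in $P$. Let $u$ be an equivariant, locally Lipschitz map from $U$ to the tree dual to $\beta$, locally constant off the lifts of a collar of $\beta$. By assumption each $G_D$ fixes a vertex. Set $\ell(D)=\diam u(D)$, which depends only on the $G$-orbit of $D$. Let $\alpha_x$, $x\in[0,1]$, be arcs foliating a rectangle in $U$, each the lift of a closed curve parallel to $\alpha$. Choose a compact set $A\subset U$ containing the rectangle and covering the collar.

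By Lemma \ref{diam}, all but finitely many of the $D$ meeting $A$ lie in a fixed compact neighbourhood of $A$. So there is $m$ such that each $G$-orbit has at most $m$ members meeting $A$. It follows that $u(D)$ meets only finitely many $G_D$-orbits of open edges, and hence that $\ell(D)<\infty$. For all but finitely many $D$ meeting $A$ we have $\ell(D)\leq c\diam D$. Orbits missing $A$ have $\ell=0$. Therefore $\Sigma=\sum_{\text{orbits}}\ell(D)^2$ is finite.

For almost every $x$, the set $\alpha_x\setminus\Omega'$ has length zero, and the quasiconformal map $s^k$ is absolutely continuous on $\alpha_x$. The endpoints of $u(s^k\alpha_x)$ are at distance at least the intersection number $i(\theta^k\alpha,\beta)$. So
\[i(\theta^k\alpha,\beta)\leq\sum_{D\cap\alpha_x\neq\emptyset}\ell(s^kD).\]
Integrating in $x$ and using the Cauchy--Schwarz inequality, we get
\[i(\theta^k\alpha,\beta)\leq c\sum_{D\cap A\neq\emptyset}\diam(D)\,\ell(s^kD)\leq c\Big(\sum(\diam D)^2\Big)^{1/2}(m\Sigma)^{1/2}.\]
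The right side does not depend on $k$, while the left side tends to infinity. So some $G_D$ contains a conjugate of $B$, and a translate of $D$ is preserved by $B$.
\end{proof}

\subsection{Mirror pairs}\label{rel}
For Theorem \ref{baker} we need to keep track of a curve. Let $\lambda\subset F$ be either empty, or a separating simple closed curve that is fixed by $\phi$ and is non-trivial in $H_0$. Let $C^*\subset C$ be the compression body obtained by compressing $F\setminus\lambda$ as far as possible. It is unique up to isotopy \cite{Bon}, so we can take it invariant. Denote its inner boundary by $S^*$. Then $S^*\setminus\lambda$ is incompressible in $C$, and the components of $S^*$ not containing $\lambda$ are parallel to components of $S$. If $\lambda$ is empty then $S^*=S$.

\begin{prop}\label{pairs}
Let $\mc P\subset S^*$ be the union of the pseudo-Anosov pieces. There is an orientation reversing involution $\iota$ of $\mc P$ that commutes with $\psi$ and lifts to a $\Gamma$-equivariant involution of $\wt{\mc P}$. No piece is preserved by $\iota$.
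\end{prop}
\begin{proof}
\emph{The case $S^*=S$.}
Choose loxodromic elements $a,b\in B$ whose axes cross in $U$. In a $B$-invariant component $D$ of $\Omega'$, take an $a$-invariant and a $b$-invariant path joining the respective fixed points. Let $\epsilon(D)$ be their algebraic intersection number. Closed curves in $S^2$ have intersection number zero, so $\epsilon(D)=-\epsilon(D')$ whenever $D\neq D'$. For the component $D=h\Omega_0$ of Proposition \ref{partner}, $\epsilon(D)=\pm1$ is the crossing sign in $P$. So $\Omega_0$ and $D$ are the only $B$-invariant components. In particular $sD=D$.

As in the proof of Proposition \ref{partner}, the groups $H_0\cap hH_0h^{-1}$ and $h^{-1}H_0h\cap H_0$ are groups of essential subsurfaces of $S$. They are normalized by $s$ and by $h^{-1}sh$ respectively, and both these elements preserve $\Omega_0$. Conjugation by $h^{-1}$ is thus an isomorphism between the groups of two mapping tori. Such an isomorphism matches the hyperbolic JSJ pieces \cite{Joh}. Hence $h^{-1}Bh$ is the group of a pseudo-Anosov piece $P'$, whose second invariant component is $h^{-1}\Omega_0$.

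The isomorphism $\pi_1P\to\pi_1P'$ preserves the peripheral classes, since these are the periodic conjugacy classes. It is induced by a unique equivariant homeomorphism of the universal covers that conjugates the pseudo-Anosov maps \cite{FLP}. This reverses orientation because $\epsilon(\Omega_0)=-\epsilon(D)$. The construction involves no choices, so its $N$-translates define a $\Gamma$-equivariant involution of $\wt{\mc P}$.

\smallskip\noindent\emph{The general case.}
Let $C'$ be the closure of $C\setminus C^*$. The surface $\partial C'\setminus\lambda$ is incompressible. By Johannson \cite{Joh}, a power of $\psi$ is isotopic to the identity off the characteristic submanifold of $(C',\partial C'\setminus\lambda)$. So each pseudo-Anosov piece of $\partial C'$ is joined, by an $I$-bundle of a $\psi$-invariant family, to such a piece. As $C'$ is a union of compression bodies, no essential annulus has both ends in $S$. Given a piece of $S^*$, cross its $I$-bundle. If this leads to $S$, apply the involution already constructed and cross back to $S^*$. This defines $\iota$.

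\smallskip\noindent\emph{No piece is preserved.}
On an invariant piece the fixed set of $\iota$ would be a system of essential curves and arcs preserved by a pseudo-Anosov map. So $\iota$ is free, and it preserves no boundary curve. Let $Q$ be the quotient of the union of the invariant pieces, and suppose $Q\neq\emptyset$. Let $X$ be obtained by attaching the twisted $I$-bundle over $Q$ to $C^*$. The map $\psi$ and the $N$-cover extend compatibly to $X$. We use $\F$ coefficients.

Choose $\sigma=\psi^{2^a}$ whose orbits on the boundary curves of the pieces all have odd length. Then $\iota$ preserves none of these orbits. So we can select, $\sigma$-invariantly, one of the two curves over each component of $\partial Q$. The sum of the selected curves bounds in $S^*$, since $\sigma-1$ is invertible on $H_1(S^*)$. Summing a bounding chain over an odd number of translates, we find an invariant one. Joining it to $Q$ by vertical annuli gives a $\sigma$-invariant two-cycle $Y$ in $X$. By Lemma \ref{dual}(3), $Y$ pairs trivially with $H^2(\Pi)$. By transfer, its preimage $Y_i$ pairs trivially with $H^2(\Pi_i)$.

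For each curve in a basis of $H_1(Q_i)$, take the vertical surface over it and prolong it through $C^*_i$ to $F_i$. The dual classes give a linear map $A\colon H_1(Q_i)\to H^1(X_i)$ with
\[\langle A(x)A(y),Y_i\rangle=x\cdot y ,\]
since the intersections in $S_i^*$ come in pairs. The class $A(x)|_{F_i}$ is dual to a cycle that bounds in $X_i$. So it annihilates the Lagrangian of Lemma \ref{dual}(2), and belongs to it. Choose a linear map $A'\colon H_1(Q_i)\to H^1(\Pi_i)$ agreeing with $A$ on $F_i$.

On $X_i$ the difference $A-A'$ comes from $H^1(X_i,F_i)$. The dimension of this space is at most the number of components of $Q_i$, which is $o(n_i)$. So $A=A'$ on a subspace of codimension $o(n_i)$, and the intersection form vanishes there. But $H_1(Q_i)$ has dimension at least $n_i|\chi(Q)|$. The radical of the form has dimension $o(n_i)$, because the boundary curves have infinite order in $N$. This is a contradiction.
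\end{proof}

\section{Balanced systems}\label{twists}
A \textbf{system} is a closed oriented surface $S$ with an orientation preserving homeomorphism $\psi$ such that $\psi-1$ is invertible on $H_1(S;\Z)$, together with an invariant decomposition into pieces and connecting annuli. We require the following.
\begin{itemize}
\item Each piece is labelled \textbf{periodic} or \textbf{paired}. The union of the paired pieces has an orientation reversing involution $\iota$ that commutes with $\psi$ and preserves no piece.
\item Some power $\psi^n$ is the identity on the periodic pieces and on the boundaries of the annuli. No power of $\psi$ exchanges the two sides of an annulus.
\end{itemize}
Spheres, disks and annuli are allowed as pieces. The map on a paired piece is otherwise arbitrary.

Form a graph whose vertices are the orbits of pieces and whose edges are the orbits of annuli. Each component of the mapping torus is a homology $S^1\times S^2$, so this graph is a forest. Write $w_x$ for the length of the orbit $x$. The \textbf{twist} of an edge $e$ is the number $c_e\in\Q$ such that $\psi^n$ is $nc_e$ right-handed Dehn twists on each of its annuli. The involution $\iota$ acts on the paired vertices and on their half-edges. A vertex with $\iota v=v$ is \textbf{self-paired}. In that case $w_v$ is even.

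Let $S_v$ be the union of the pieces of $v$, and $\widehat S_v$ the result of capping it with disks. For $v$ periodic set $\sigma_v(k)=\sum\cot(\vartheta/2)$, summed over the rotation angles $\vartheta$ at the isolated fixed points of $\psi^k$ on $\widehat S_v$.

Suppose that the vertices of each tree are partitioned into \textbf{blocks}. A \textbf{block path} is an embedded path joining two vertices of the same block. An edge is \textbf{trivial} if it lies on no block path. Two non-trivial edges $e,e'$ are \textbf{equivalent} if they lie on the same block paths and $w_e=w_{e'}$.

\begin{defi}
A system with blocks is \textbf{balanced} if the following hold.
\begin{enumerate}
\item[(B1)] The block of a paired vertex $v$ is $\{v,\iota v\}$ if its pieces have positive genus, and $\{v\}$ otherwise. On each block of periodic vertices $\sum\sigma_v=0$.
\item[(B2)] Let $f$ be a half-edge at a paired vertex. Either the edges of $f$ and $\iota f$ are both trivial, or they are equivalent and $\iota f\neq f$.
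\item[(B3)] On each equivalence class of edges $\sum c_e=0$.
\end{enumerate}
\end{defi}

By Lemma \ref{tori} and Proposition \ref{pairs}, a Nielsen--Thurston decomposition of $S^*$ containing $\lambda$ is a system, with the pseudo-Anosov pieces paired. Here we isotope $\psi$ near $\partial\mc P$, equivariantly with respect to $\iota$, to make it periodic on $\partial\mc P$. We also insert a periodic annular piece in each annulus whose sides get exchanged.

\begin{prop}\label{balanced}
The system $S^*$ has blocks that make it balanced, and in which each vertex of genus zero is a block by itself.
\end{prop}
\begin{proof}
\emph{The blocks.}
Let $\Lambda\subset H^1(\Pi;\Q_2)$ be the space of classes vanishing on all the annuli. Its image $\overline\Lambda$ in $\bigoplus_vH^1(\widehat S_v;\Q_2)$ is a symplectic reduction of the Lagrangian of Lemma \ref{dual}(2). So it is an invariant Lagrangian, defined over $\Q$. Let $\omega_v$ be the pull-back to $\Lambda$ of the intersection form of $\widehat S_v$.

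A function $b$ on the vertices satisfies $\sum b(v)\omega_v=0$ exactly when the diagonal operator $b$ preserves $\overline\Lambda$. These functions therefore form a unital algebra, and so they are the functions constant on the parts of a partition. We take these parts as blocks. Each tree has an invariant fundamental class, so it is a union of blocks by Lemma \ref{dual}(3). A vertex of genus zero is a block by itself.

The space $\overline\Lambda$ is the direct sum of Lagrangians, one for each block. For a block of periodic vertices the $G$-signature theorem gives $\sum\sigma_v=0$. On the paired pieces the classes in $\Lambda$ are $\iota$-invariant. So $\omega_v+\omega_{\iota v}=0$, and $\{v,\iota v\}$ is a union of blocks. If $v\neq\iota v$, its Lagrangian is the graph of $\iota^*$, and so $\omega_v\neq0$ when the genus is positive. This proves (B1).

\smallskip\noindent\emph{Heisenberg quotients.}
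Let $\mc F$ be the rational span of the unit flows along block paths. It consists of the flows whose divergence sums to zero on each block. Given $\chi\in\mc F\otimes\Q_2$, there is therefore $\beta=\sum x_j\otimes y_j\in\Lambda\otimes\Lambda$ such that the divergence of $\chi$ at $v$ is $\omega_v(\beta)$. Each $\omega_v$ is $t$-invariant, so we can take $\beta$ in the generalized $1$-eigenspace of $t$. By Lemma \ref{dual}(3), $\sum x_jy_j=0$ in $H^2(\Pi;\Q_2)$. Hence there is a continuous $u\colon\Pi\to\Q_2$ with
\[u(\gamma\gamma')=u(\gamma)+u(\gamma')+\sum x_j(\gamma)y_j(\gamma').\]

The functions $x_j,y_j,u$ define a homomorphism from $\Pi$ to a Heisenberg group over $\Q_2$, which sends the cores of the annuli into the centre. The boundary of a piece is a product of commutators, so the sum of $u$ over $\partial S_v$ is $\omega_v(\beta)$. Average $(\beta,u)$ over $1,t,\dots,t^{n-1}$. A flow on a forest is determined by its divergence, so the core $\gamma$ of any annulus of $e$ now satisfies
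\begin{equation}\label{u}
u(\gamma)=\chi(e)/w_e .
\end{equation}
With the boundary orientations, a boundary curve of a paired piece is conjugate in $N$ to the inverse of its image under $\iota$. So the outflows satisfy $\chi(\iota f)=-\chi(f)$ for all $\chi$. This proves (B2).

\smallskip\noindent\emph{The twists.}
The image of $\Pi$ in the Heisenberg group is profinite. So $\Pi$ has a unitary representation $\rho$ with finite image such that $\rho(\gamma)$ is the scalar $e^{2\pi iu(\gamma)}$ for each core $\gamma$. Here we view $\Q_2/\Z_2$ inside $\R/\Z$.

Attach the $I$-bundle over $\mc P/\iota$ to $C^*$. The new inner boundary $S'$ is a union of periodic pieces and annuli, and $\psi^n$ acts on it as a product of Dehn twists. Enlarge $n$ so that $t^n$ acts trivially on a quotient $\Pi/\Pi_i$ through which $\rho$ factors, and on $S'_i$ off the twisting annuli. Add a collar $S'\times[0,1]$ and drill out a copy of each core at level $1/2$. Extend $\psi^n$ as a product below that level and as the identity above it. We get a three-manifold $X$ with a homeomorphism $\Psi$. It equals $\phi^n$ on $F$, the identity on $S'\times1$, and $nc_e$ Dehn twists on each new torus.

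Glue the mapping torus of $\Psi^k$ to $V/t^{nk}$. The representation $\rho$ extends over the resulting four-manifold $W_k$. By the Wang sequence and Lemma \ref{dual}, its ordinary and $\rho$-twisted Betti numbers are bounded independently of $k$. So
\[\operatorname{sign}_\rho(W_k)/\dim\rho-\operatorname{sign}(W_k)\]
is bounded. This defect is a sum of invariants of the boundary components \cite{APS}; for $\rho$ with finite image this holds for topological manifolds, by bordism. The contribution of $S'\times S^1$ does not depend on $k$. The other components are circle bundles over tori on which $\rho$ is scalar. By \cite{CG2}, such a bundle with Euler number $m$ and holonomy $e^{2\pi ix}$ on the fibre contributes $\pm2m\,q(x)+O(1)$, with a universal sign. Here $q$ is the $1$-periodic function equal to $x(1-x)$ on $[0,1]$. Letting $k\to\infty$ and using \eqref{u}, we get
\[\sum_ew_ec_e\,q\big(\chi(e)/w_e\big)=0 .\]

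The rational flows for which all the $\chi(e)/w_e$ lie in $\Z[1/2]$ are dense in $\mc F\otimes\R$. So the identity holds for all real flows. For a generic $\chi$, the number $|\chi(e)|/w_e$ vanishes exactly on the trivial edges, and its other level sets are the equivalence classes. Finally, the functions $x\mapsto q(ax)$ for distinct $a>0$ are linearly independent, since $q(ax)$ has its first positive corner at $x=1/a$. Applying the identity to the flows $x\chi$ gives (B3).
\end{proof}

\section{Extending the monodromy}\label{moves}
A \textbf{reduction} of $(S,\psi)$ is an oriented cobordism from $S$ to another surface, with an extension of $\psi$, such that the mapping torus of the cobordism has no rational homology in degrees zero and one relative to that of $S$. Reductions can be composed. An example is a \textbf{compression}, in which the cobordism consists of two-handles and three-handles. We say that $(S,\psi)$ is \textbf{null} if it reduces to the empty set. Then each orbit of components is null.

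\subsection{Branches}
Let $M$ be a component of the mapping torus of a system. An edge cuts $M$ into two \textbf{branches}. Suppose that $M_1$ and $M_2$ are branches with disjoint interiors. Then $H_1(M_1,\partial M_1)\oplus H_1(M_2,\partial M_2)$ is a quotient of $H_1(M)=\Z$. So for each prime $p$ one of the two is \textbf{$p$-solid}, meaning that $H_1(M_j,\partial M_j;\Z_{(p)})=0$.

A $p$-solid branch is a $\Z_{(p)}$-homology solid torus. The number $w_x$ generates the image in $H_1(M)$ of the homology of the part of $M$ corresponding to $x$. So if a $p$-solid branch is cut off by $e$, the $p$-part of $w_e$ divides $w_x$ for each vertex or edge $x$ in it.

\begin{lem}\label{branch}
\begin{enumerate}
\item If an edge $e$ separates $x$ from $y$, and $w_x=w_y$, then $w_e$ divides $w_x$.
\item Suppose that $e,e'$ cut off disjoint branches and that $w_e=w_{e'}$. Any gluing of the two branches that matches their fibrations is a homology $S^1\times S^2$.
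\end{enumerate}
\end{lem}
\begin{proof}
For each $p$ one side of $e$ is $p$-solid, which gives (1). In (2), one of the two branches is $p$-solid. So over $\Z_{(p)}$ the glued manifold has the homology of the other branch with its fibres capped by disks. That is obtained from $M$ by a compression, and is a homology $S^1\times S^2$.
\end{proof}

We call the operation in (2) \textbf{splicing} $e$ to $e'$. In each use below the new edge has twist $c_e+c_{e'}$.

\begin{lem}\label{cone}
Let $v$ be a periodic vertex. The orbifold $\widehat S_v/\psi$ is a sphere. A curve enclosing two points of the same order, and no other cone point, lifts homeomorphically to $\widehat S_v$. If $\sigma_v=0$, then $\psi$ extends over handlebodies bounded by $\widehat S_v$.
\end{lem}
\begin{proof}
The mapping torus of $\widehat S_v$ has $H_1=\Z$, so the first homology of the orbifold is cyclic. Hence the orbifold is a sphere, and each prime divides the orders of at most two cone points. The monodromies of the cyclic cover about the cone points sum to zero. If two points have order $a$, the sum of their monodromies thus has order both dividing $a$ and prime to $a$, and it vanishes. This gives the lifting statement. Compressing along the lifts removes the two points, splits off some spheres, and does not change $\sigma_v$.

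Suppose $\sigma_v=0$, and let $a>1$ be the largest cone order. If $a>2$ occurred only once, some $\psi^k$ would have a single orbit of fixed points, with angle different from $\pi$, and $\sigma_v(k)$ would not vanish. If $a=2$, it occurs twice because the monodromies sum to zero. So we can compress until there are no cone points. Only spheres are then left.
\end{proof}

\subsection{The induction}

\begin{prop}\label{null}
A balanced system is null. If it has no self-paired vertex, then $\psi$ extends over a union of handlebodies.
\end{prop}
\begin{proof}
We describe moves that give a balanced system with a smaller total number of vertices and edges. Each is a reduction. All but (b) are compressions, possibly trivial, and none creates a self-paired vertex.

\smallskip\noindent(a) \emph{There are trivial edges.} Compress along all of them. By (B2) the involution extends over the capping disks.

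From now on there are no trivial edges. Note that if $e\neq e'$ are equivalent, the two outer branches together form a union of blocks. So splicing $e$ to $e'$ preserves the block paths, the equivalences, and the sums in (B3).

\smallskip\noindent(b) \emph{A vertex $v$ is self-paired.} Attach the $I$-bundle over $S_v/\iota$. The mapping torus of $S_v$ is a connected double cover of that of $S_v/\iota$, so it surjects on rational homology, and this is a reduction. By (B2) it removes $v$ and splices its edges in equivalent pairs.

\smallskip\noindent(c) \emph{An edge of twist zero joins two periodic vertices.} Isotope $\psi$ to be periodic on its annuli. Merge the two vertices, and merge their blocks. The functions $\sigma_v$ add, since the capping disks that disappear have opposite angles. The new space of flows $\mc F$ is the restriction of the old one. Two edges lie on the same block paths exactly when their coordinates on $\mc F$ agree up to sign, so the equivalences do not change.

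\smallskip\noindent(d) \emph{The two halves of an edge $e$ of twist zero are exchanged by $\iota$.} Let $v$ and $\iota v$ be its endpoints. Compose $\iota|_{S_v}$ with a power of $\psi$ so that it matches the two sides of each annulus of $e$. The union of $S_v$, $S_{\iota v}$ and these annuli is then, equivariantly up to isotopy, the double of $S_v$ along the curves of $e$. Attach $S_v\times I$ to it. Every component of $S_v$ meets $e$, so this is a compression. It removes $v$ and $\iota v$, and splices their other edges in equivalent pairs.

\smallskip\noindent(e) \emph{Two equivalent edges $e\neq e'$ meet at a periodic vertex $v$.} Since $w_e=w_{e'}$, they give two points of the same order in $\widehat S_v/\psi$. Compress along the lifts of a curve enclosing only these two punctures, as in Lemma \ref{cone}. This splits off periodic annuli, which splice $e$ to $e'$. What remains of $v$ keeps its block and its function $\sigma_v$.

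\smallskip\noindent(f) \emph{Two equivalent edges $e\neq e'$ meet at a paired vertex $v\neq\iota v$.} By (B2), a block path through $e$ and $e'$ passes through $\iota v$. Say that $e'$ points towards $\iota v$. A block path through a third edge at $v$ would also reach $\iota v$. It would contain $e'$, and hence $e$, which is impossible. So $v$ has valence two. The path from $v$ to $\iota v$ contains $e'$ but not $e$, so $v$ has genus zero by (B1). By Lemma \ref{branch}(1), $w_e=w_{e'}=w_v$. Hence the pieces of $v$ and $\iota v$ are annuli, with opposite twists. Absorb them in the adjacent edges, which all belong to one class.

\smallskip\noindent(g) \emph{A vertex $v$ is isolated and not self-paired.} If it is periodic, fill it by (B1) and Lemma \ref{cone}. If it is paired, then $\iota v$ lies in another tree. So both consist of spheres by (B1), and we fill them with balls.

\smallskip
It remains to see that one of the moves applies to a non-empty system. Suppose that (a)--(d) and (g) do not. If an edge were alone in its class, it would have twist zero by (B3), and (c) or, by (B2), (d) would apply. So every edge is equivalent to another one.

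Choose equivalent edges $e\neq e'$ at minimal distance. Suppose that an edge $d$ lies between them, and let $d'\neq d$ be equivalent to $d$. A block path through $e$ contains all four edges. By minimality they occur, up to symmetry, in the order $e,d,e',d'$. So $d$ and $e'$ lie on the same block paths. By Lemma \ref{branch}(1), $w_d$ and $w_{e'}$ divide each other. Thus $d$ is equivalent to $e'$, contradicting minimality. Hence $e$ and $e'$ share a vertex, and (e) or (f) applies.
\end{proof}

\section{Fibered slice knots}

\subsection{Rational balls and handlebodies}
Here we take $\lambda$ empty, so that $S^*=S$.

\begin{proof}[Proof of Theorem \ref{rational}]
By Propositions \ref{balanced} and \ref{null}, $S$ is null, and hence so is $(F,\phi)$. The mapping torus of a reduction to the empty set is a smooth four-manifold with boundary $S^3_0(K)$ and $b_1=1$. It has $b_3=0$ and Euler characteristic zero, so it is a rational homology circle. Attach a two-handle that undoes the surgery. This gives a rational homology ball with boundary $S^3$, in which $K$ bounds the cocore.

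It follows that $S^3_{\pm1}(K)$ bound rational homology balls, so $V_0(K)=V_0(-K)=0$. By \cite[Proposition 3.11]{Hom}, $CFK^\infty(K)$ is then stably equivalent to the complex of the unknot. Apply this to $K=K_0\#-K_1$. The listed invariants depend only on the stable class \cite{Hom,Alf}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ribbon}]
Suppose that $K$ is slice. The characteristic polynomial of $\psi$ on $H^1(\widehat S_v)$ is a polynomial in $t^{w_v}$ that divides $\Delta_K$. So by hypothesis every vertex with $w_v$ even has genus zero.

Let $v$ be self-paired, so that $w_v$ is even. If $v$ has a non-trivial edge then by (B2) it has two. One of the two branches beyond them is $2$-solid, so all its vertices have even orbit length, and hence genus zero. These vertices are blocks by themselves. This is impossible, as the branch contains an end of a block path.

So after move (a) the self-paired vertices are unions of spheres, which we fill with balls. By Proposition \ref{null}, $\phi$ extends over a handlebody. The remaining implications follow from \cite[Theorem 5.1]{CG} and Freedman's theorem that a homotopy four-ball bounded by $S^3$ is homeomorphic to $B^4$.
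\end{proof}

\subsection{Tight fibered knots}
Reductions also make sense for surfaces with boundary, the cobordism being a product near the boundary.

\begin{lem}\label{tight}
The monodromy of a tight fibered knot $J$, or of its mirror, has no reduction to a connected surface of smaller genus.
\end{lem}
\begin{proof}
Fill the mapping torus of the reduction along the meridian of $J$. This gives a smooth cobordism from $S^3$ to a connected three-manifold. It has $b_1=0$ and Euler characteristic zero, so it is a rational homology cobordism. In it $J$ bounds a surface of genus less than $g(J)$. Double the cobordism along its other end, and cap the second $S^3$ with a ball. We get a rational homology ball. By \cite[Theorem 1.1]{OS}, $|\tau(J)|$ is a lower bound for the genus in such a ball. This contradicts $\tau(J)=g(J)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{baker}]
Let $K_0$ and $K_1$ be tight, fibered and topologically concordant. By Theorem \ref{rational} they have the same $\tau$, hence the same genus, which we may assume positive. The closed fiber of $K=K_0\#-K_1$ is the union of the two fibers along a curve $\lambda$ fixed by $\phi$.

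The closed monodromy of $K_0$ is not null, for otherwise $\tau(K_0)=0$. If $\lambda$ were trivial in $H_0$ it would bound a disk in $C$, invariant up to isotopy. The closed monodromy of $K_0$ would then compress to a union of orbits of $S$, and so would be null. Hence $\lambda$ is non-trivial, and we can form the balanced system $S^*$ of Section \ref{rel}.

The components of $S^*$ not containing $\lambda$ are null by Proposition \ref{null}. Filling them gives reductions of the two fibers, so $S^*=F$ by Lemma \ref{tight}.

The same reasoning applies to moves (a) and (b). The edge of $\lambda$ is not trivial, or move (a) would show that the closed monodromy of $K_0$ is null. If another edge were trivial, move (a) followed by filling the components not containing $\lambda$ would lower the genus of a fiber. So there are no trivial edges. If a vertex were self-paired, move (b) followed by the same filling would lower the genus of a fiber, because a pseudo-Anosov piece has negative Euler characteristic. So there are no self-paired vertices.

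By Proposition \ref{null}, $\phi$ extends over a handlebody, and by \cite{CG} $K$ is homotopy ribbon. We finish as Baker does in the ribbon case. The prime summands of $K_0$ and $K_1$ are tight, since $\tau$ and the genus are additive. They are therefore minimal under homotopy ribbon concordance among fibered knots in homology spheres \cite[Lemma 2 and proof of Theorem 3]{Bak}. By Miyazaki \cite[Theorem 5.5]{Miy}, if a sum of such minimal prime fibered knots is homotopy ribbon, then its summands can be arranged in pairs $\{J,-J\}$. The sign of $\tau$ shows that each pair consists of a summand of $K_0$ and a summand of $-K_1$. Hence $K_0=K_1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{lspace}]
A linear relation is a concordance between two connected sums of prime tight fibered knots. The sums are tight, hence isotopic, and the relation is trivial by uniqueness of prime decomposition. Non-trivial $L$-space knots are prime, fibered and tight; see \cite[Lemma 3.2]{AT}.
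\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AT} T. Abe and K. Tagami, \emph{Fibered knots with the same $0$-surgery and the slice-ribbon conjecture}, Math. Res. Lett. 23 (2016).
\bibitem{AR} I. Agol and Q. Ren, \emph{Ribbon concordance of fibered knots and compressions of surface homeomorphisms}, arXiv:2603.10884.
\bibitem{Alf} A. Alfieri, \emph{Upsilon type concordance invariants}, arXiv:1709.01594.
\bibitem{APS} M. Atiyah, V. Patodi and I. Singer, \emph{Spectral asymmetry and Riemannian geometry II}, Math. Proc. Cambridge Philos. Soc. 78 (1975).
\bibitem{Bak} K. Baker, \emph{A note on the concordance of fibered knots}, J. Topol. 9 (2016).
\bibitem{Bon} F. Bonahon, \emph{Cobordism of automorphisms of surfaces}, Ann. Sci. \'Ecole Norm. Sup. 16 (1983).
\bibitem{Bon2} F. Bonahon, \emph{Bouts des vari\'et\'es hyperboliques de dimension 3}, Ann. of Math. 124 (1986).
\bibitem{BT} M. Borodzik and M. Teragaito, \emph{Hyperbolic L-space knots not concordant to algebraic knots}, arXiv:2404.11286.
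\bibitem{CG2} A. Casson and C. Gordon, \emph{On slice knots in dimension three}, Proc. Sympos. Pure Math. 32 (1978).
\bibitem{CG} A. Casson and C. Gordon, \emph{A loop theorem for duality spaces and fibred ribbon knots}, Invent. Math. 74 (1983).
\bibitem{Cha} J. C. Cha, \emph{Link concordance, homology cobordism, and Hirzebruch-type defects from iterated $p$-covers}, arXiv:0705.0088.
\bibitem{CHH} T. Cochran, S. Harvey and P. Horn, \emph{Higher-order signature cocycles for subgroups of mapping class groups and homology cylinders}, Int. Math. Res. Not. (2012).
\bibitem{COT} T. Cochran, K. Orr and P. Teichner, \emph{Knot concordance, Whitney towers and $L^2$-signatures}, Ann. of Math. 157 (2003).
\bibitem{CKP} A. Conway, M. H. Kim and W. Politarczyk, \emph{Non-slice linear combinations of iterated torus knots}, arXiv:1910.01368.
\bibitem{FK} T. Fack and H. Kosaki, \emph{Generalized $s$-numbers of $\tau$-measurable operators}, Pacific J. Math. 123 (1986).
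\bibitem{FLP} A. Fathi, F. Laudenbach and V. Po\'enaru, \emph{Travaux de Thurston sur les surfaces}, Ast\'erisque 66--67 (1979).
\bibitem{Hed} M. Hedden, \emph{Notions of positivity and the Ozsv\'ath--Szab\'o concordance invariant}, J. Knot Theory Ramifications 19 (2010).
\bibitem{HKL} M. Hedden, P. Kirk and C. Livingston, \emph{Non-slice linear combinations of algebraic knots}, J. Eur. Math. Soc. 14 (2012).
\bibitem{Hom} J. Hom, \emph{A survey on Heegaard Floer homology and concordance}, J. Knot Theory Ramifications 26 (2017).
\bibitem{Joh} K. Johannson, \emph{Homotopy equivalences of 3-manifolds with boundaries}, Lecture Notes in Math. 761, Springer, 1979.
\bibitem{Lit} R. Litherland, \emph{Signatures of iterated torus knots}, in Lecture Notes in Math. 722, Springer, 1979.
\bibitem{Luck} W. L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.
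\bibitem{LS} W. L\"uck and T. Schick, \emph{$L^2$-torsion of hyperbolic manifolds of finite volume}, Geom. Funct. Anal. 9 (1999).
\bibitem{Mar} A. Marden, \emph{Outer circles}, Cambridge University Press, 2007.
\bibitem{McM} C. McMullen, \emph{Iteration on Teichm\"uller space}, Invent. Math. 99 (1990).
\bibitem{Mil} J. Milnor, \emph{Infinite cyclic coverings}, in Conference on the Topology of Manifolds, Prindle, Weber and Schmidt, 1968.
\bibitem{Miy} K. Miyazaki, \emph{Nonsimple, ribbon fibered knots}, Trans. Amer. Math. Soc. 341 (1994).
\bibitem{OS} P. Ozsv\'ath and Z. Szab\'o, \emph{Knot Floer homology and the four-ball genus}, Geom. Topol. 7 (2003).
\bibitem{Sch} O. Schramm, \emph{Transboundary extremal length}, J. Anal. Math. 66 (1995).
\bibitem{Thu} W. Thurston, \emph{Hyperbolic structures on 3-manifolds, II}, arXiv:math/9801045.
\end{thebibliography}
\end{document}
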